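\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\s}{\mathbf s}
\newcommand{\Fuk}{\mathrm{Fuk}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Jac}{\mathrm{Jac}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\title{The Fukaya Categories of Fano Compactifications of Cluster Varieties}
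\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Fano manifold containing a really full rank sink-recurrent cluster variety as the complement of a log canonical anticanonical divisor. We prove that the monotone Fukaya category of $X$ is equivalent to the category of matrix factorizations of the disc potential on the dual cluster variety, and that the quantum cohomology of $X$ is the Jacobian ring of this potential. The generators are products of tori and nodal spheres, one for each critical point. This proves the Fukaya half of the Marsh--Rietsch--Williams conjecture for every Fano small desingularization of a closed positroid variety, and its analogue in all Lie types. The proof is a general method for carrying mirror symmetry across an anticanonical divisor. It needs neither normal crossings, nor semisimplicity, nor prior knowledge of quantum cohomology.
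\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Homological mirror symmetry (HMS) for a Fano manifold $X$ should be a deformation of HMS for the complement $U$ of an anticanonical divisor. If $U$ is mirror to a variety $Y$, then restoring the divisor should turn on a function $W$ on $Y$, and the Fukaya category of $X$ should become the category of matrix factorizations of $W$. In this paper we prove this for all Fano compactifications of really full rank sink-recurrent cluster varieties (Theorem \ref{main}).

\subsection{Scientific Context: From Open to Closed HMS for Positroid Varieties}

Let $\Pi$ be an open positroid variety, with closure $\overline\Pi$ in a Grassmannian. From the work of Marsh--Rietsch \cite{MR} and Rietsch--Williams \cite{RW}, Hlavinka extracts the following statement.

\begin{conj}[The MRW conjecture, {\cite[Conjecture 1.1]{Hl}}]\label{MRW}
There are a function $W\colon\Pi\to\C$ and a small desingularization $X\to\overline\Pi$ with
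$$\Fuk(X)\simeq\MF(\Pi,W)\qquad\text{and}\qquad\Coh(X)\simeq FS(\Pi,W).$$
\end{conj}

She proposes to begin with the open statement that $\Pi$ is its own mirror, and she constructs mirrors for really full rank acyclic cluster varieties. Hu and Shende \cite{HS1} prove the open statement for all sink-recurrent cluster varieties of full rank, positroid varieties among them. It remains to put the boundary back. We do this for the first equivalence, for which \cite{Hl} records only the toric case and Castronovo's result on $Gr(k,n)$ with $n$ prime \cite{Ca}.

There are three obstacles. The boundary divisor rarely has normal crossings, even in a Grassmannian. Critical points of $W$ may lie outside every cluster torus, where the cluster Lagrangian tori do not see them \cite{CGSS}. Finally, critical points may be degenerate, and in general there is no presentation of quantum cohomology with which to check that enough Lagrangians have been found.

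\subsection{Results: HMS Across an Anticanonical Divisor}

A \emph{Fano compactification} of a cluster variety $U$ is a Fano manifold $X$ containing $U$ as an open subset, such that the cluster volume form has a pole along every component of $X\setminus U$. We give $X$ a K\"ahler form in the class $c_1(X)$.

We write $\Fuk(X)_w$ for the split-closed derived monotone Fukaya category over $\C$ at the value $w$ of the disc count. Its objects include the usual embedded monotone branes. They also include \emph{nodal tori}: immersed products $(S^2)^a\times T^{n-2a}$ in $U$ in which each sphere has one double point (Definition \ref{nodal}). No bounding cochains are needed for these. Categories of matrix factorizations are also split-closed.

\begin{thm}\label{main}
Let $X$ be a Fano compactification of a really full rank sink-recurrent cluster variety $U$, and let $U^\vee$ be the dual cluster variety. There is a regular function $W$ on $U^\vee$, restricting on each cluster torus to the disc potential of a monotone Lagrangian torus in $X$, with the following properties.
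\begin{enumerate}
\item $W$ has finitely many critical points. For every $w\in\C$,
$$\Fuk(X)_w\simeq\MF(U^\vee,W-w),$$
and the left side is split-generated by nodal tori, one for each critical point in $W^{-1}(w)$.
\item There is a ring isomorphism $QH^*(X)\cong\Jac(W)$ taking $c_1(X)$ to $W$, and the closed--open map $QH^*(X)\to\bigoplus_wHH^*(\Fuk(X)_w)$ is an isomorphism.
\end{enumerate}
\end{thm}

This follows from three results, of which the first two do not mention cluster algebras. We write $SH^*$ for symplectic cohomology and $\cW$ for the split-closed derived wrapped Fukaya category.

\begin{thm}\label{ss}
Let $X$ be a Fano manifold, let $D$ be an anticanonical divisor with $(X,D)$ log canonical, and put $U=X\setminus D$. There is a convergent spectral sequence
$$E_1=SH^*(U)[q^{\pm1}]\ \Longrightarrow\ QH^*(X)[q^{\pm1}],\qquad |q|=2,$$
whose $j$-th differential is $q^j$ times a map of degree $1-2j$.
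\end{thm}

\begin{thm}\label{criterion}
In the setting of Theorem \ref{ss}, suppose that $\cW(U)\simeq\Coh(Y)$ for a smooth affine variety $Y$. Suppose that every point sheaf $\cO_y$ corresponds, up to shift, to a nodal torus $L_y$, and that at least one $L_y$ is an embedded torus. Then there is $W\in\cO(Y)$ such that $W(y)$ is the count of Maslov index $2$ discs on $L_y$, and $(1)$ and $(2)$ of Theorem \ref{main} hold with $Y$ in place of $U^\vee$.
\end{thm}

\begin{thm}\label{points}
For a really full rank sink-recurrent cluster variety $U$, every point sheaf of $U^\vee$ corresponds, up to shift, to a nodal torus in $U$. The points of each cluster torus of $U^\vee$ correspond to the rank one local systems on an embedded exact torus.
\end{thm}

\subsection{Applications to Positroid and Flag Varieties}

\begin{cor}\label{positroid}
The first equivalence of Conjecture \ref{MRW} holds for every small desingularization $X\to\overline\Pi$ with $X$ Fano. More generally, let $X$ be a Fano small desingularization of a projected Richardson variety in any $G/P$. Then Theorem \ref{main} applies to $X$, with $U^\vee$ an open Richardson variety for the Langlands dual group.
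\end{cor}

This covers infinitely many singular Grassmannian Schubert varieties (Example \ref{singular}), all smooth Fano Schubert varieties, and all $G/P$. Proposition \ref{explicit} computes $W$ in cluster coordinates when each boundary divisor has an optimized seed. We make no claim about the second equivalence of Conjecture \ref{MRW}, or about desingularizations which are not Fano.

\subsection{Outline and Related Work}

Section 2 collects the cluster theory and realizes isolated cluster charts as Liouville subdomains. Section 3 treats nodal tori and proves Theorem \ref{points}. Section 4 proves Theorem \ref{ss}, Section 5 proves Theorems \ref{criterion} and \ref{main}, and Section 6 contains the applications.

The deformation picture is due to Seidel \cite{Se1} and Auroux \cite{Au}. For simple crossings divisors, Theorem \ref{ss} is due to Borman, Sheridan and Varolgunes \cite{BSV}; see \cite{PS} for smooth divisors, and \cite{Gat} for rigidity of skeleta for some other singular divisors. Our proof follows McLean \cite{McL} in combining index bounds with the stable displaceability of $D$. Locality in small action windows, and interpolation between rescaled domains, have precedents in \cite{Gr,TV,Sun}. The function $W$ is the Borman--Sheridan class studied by Tonkonog \cite{To}.

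Hong, Kim and Lau \cite{HKL} used nodal spheres to reach the missing points in the mirror of $Gr(2,n)$, and our treatment of immersed bubbling follows the idea of Alston and Bao \cite{AB}. The passage from a Floer algebra to matrix factorizations is due to Cho--Hong--Lau \cite{CHL} and Smith \cite{Sm}. For $G/P$, the presentation of quantum cohomology as a Jacobian ring is known \cite{Ri,Chow}; we do not use it. From the preprints of Hu and Shende we use Theorem \ref{HS} and some facts about seeds. Theorems \ref{ss} and \ref{criterion} are independent of their work.

\section{Cluster Varieties and B-Side Preliminaries}

\subsection{Background on Cluster Varieties}

A seed $\s$ consists of cluster variables $x_1,\dots,x_n$, a set of mutable indices, and an extended exchange matrix $\tilde B$ with skew-symmetrizable principal part $B$. We write $c_k$ for the columns of $\tilde B$ and put $y_k=x^{c_k}$. Frozen variables are inverted. The seed is \emph{really full rank} (RFR) if the $c_k$ are part of a basis of $\Z^n$.

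The \emph{sink-recurrent} seeds form the smallest mutation-closed class with two properties. It contains the seeds with $B=0$. It contains any seed with a sink $k$ such that freezing $k$, and freezing $k$ together with its neighbors, both give seeds in the class. Sink-recurrent seeds are locally acyclic and have reddening sequences; see \cite[\S1]{HS1} and \cite[Lemma 2.2]{HS2}.

In this section $U$ is the cluster variety of an RFR sink-recurrent seed. It is smooth and affine, with volume form $\Omega=\pm\bigwedge_jd\log x_j$. The basic example is
$$M=\{x\check x=1+y\}\subset\C^2\times\C^*.$$
Let $I$ be a set of pairwise nonadjacent mutable indices. The \emph{isolated chart} $U_{\s,I}=\{x_j\ne0\text{ for }j\notin I\}$ is the cluster variety obtained by freezing all indices outside $I$ \cite{Mu}. Complete the $y_i$, $i\in I$, to a basis for the monomials in the $x_j$, $j\notin I$, and put $\check x_i=(1+y_i)/x_i$. As in \cite[Proposition 2.28]{Hl}, this gives
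\begin{equation}\label{chart}
U_{\s,I}\cong M^I\times(\C^*)^{n-2|I|}.
\end{equation}

The \emph{dual} $U^\vee$ is the space denoted $\mathcal X(\tilde B^\vee)$ in \cite{HS1}. It is a torus quotient of the product of a torus with the principal coefficient cluster variety of $-B^{\mathsf T}$. Since $\s$ is RFR, it is a smooth affine variety of dimension $n$. Each seed gives an open torus $T_\s^\vee\subset U^\vee$ with coordinates $\chi_j$, and mutation at $k$ acts by
\begin{equation}\label{mutation}
\chi_k'=\chi_k^{-1},\qquad\chi_i'=\chi_i\,\chi_k^{[-\tilde B_{ik}]_+}(1+\chi_k)^{\tilde B_{ik}}\quad(i\ne k).
\end{equation}
The isolated chart $U^\vee_{\s,I}$ is the spectrum of the ring of Laurent polynomials on $T_\s^\vee$ that remain Laurent after each single mutation in $I$ \cite{BFZ}. By local acyclicity, these charts cover $U^\vee$ \cite{Mu}.

\begin{thm}[{\cite[Theorem 1.3]{HS1}, \cite[Theorem 1.7]{HS2}}]\label{HS}
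Give $U$ the Liouville structure of an affine variety and the grading defined by $\Omega$. Then $\cW(U)\simeq\Coh(U^\vee)$.
\end{thm}

We use only the existence of this equivalence.

\subsection{Isolated Charts as Liouville Subdomains}

An affine open subset is not in general a Liouville subdomain, as $\C^*\subset\C$ shows. Isolated charts are, because the inverted variables have approximate inverses on $U$.

\begin{lem}\label{inverse}
For each mutable $j$ there is $g_j\in\cO(U)$ such that $x_jg_j\in1+y_j\,\Z[y_k:k\text{ mutable}]$.
\end{lem}

\begin{proof}
A reddening sequence gives a cluster variable with $g$-vector $-e_j$. Multiplying it by a frozen monomial gives $g_j=x_j^{-1}F(y)$, where $F$ is its $F$-polynomial. By \cite[Theorem 4.9]{GHKK} this is a theta function, so its terms are given by broken lines with initial exponent $-e_j$. The first bend of such a line is at a wall whose normal vector has positive $j$-th coordinate. Hence every nonconstant term of $F$ is divisible by $y_j$.
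\end{proof}

Fix a standard K\"ahler potential $\varphi$ for the affine variety $U$. Points $\tau\in\R_{>0}^n$ with $y_i(\tau)=1$ for $i\in I$ act on $U_{\s,I}$ by rescaling the cluster. Call $\tau$ \emph{deep} if $y_k(\tau)$ is sufficiently small for every mutable $k\notin I$. Since $\s$ is RFR, the deep points form a nonempty set which is convex in logarithmic coordinates.

\begin{prop}\label{embed}
Each pair $(\s,I)$ determines an isotopy class of graded Liouville embeddings of $U_{\s,I}$ in $U$. For $I=\emptyset$ this gives an exact torus $L_\s\subset U$. The embedding of $U_{\s,I}$ takes its own torus $L_\s$ to that of $U$. The embeddings for $(\s,\{k\})$ and $(\mu_k\s,\{k\})$ agree.
\end{prop}

\begin{proof}
Let $C$ be a large sublevel set of a strictly plurisubharmonic exhaustion $\psi$ of $U_{\s,I}$. For mutable $j\notin I$, Lemma \ref{inverse} writes $x_jg_j-1$ as a sum of weight vectors in $\cO(U_{\s,I})$, each with weight a nontrivial product of the $y_k$, $k\notin I$. So for deep $\tau$ we have $|x_jg_j-1|<1/2$ on $\tau C$, and hence on its holomorphic hull in $U$. That hull therefore lies in $U_{\s,I}$. On it, $x_j^{-1}=g_j\sum_l(1-x_jg_j)^l$ is a uniform limit of regular functions on $U$. So the hulls of $\tau C$ in $U$ and in $U_{\s,I}$ coincide, and $\tau C$ is holomorphically convex in $U$.

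It follows that $\psi\circ\tau^{-1}$ extends from $\tau C$ to a strictly plurisubharmonic function on $U$, equal to $A\varphi+\mathrm{const}$ outside a compact set for some $A>0$ \cite[Chapter 5]{CE}. This makes $\tau C$ a Liouville subdomain, after a Stein homotopy of $U$. The choices of $\psi$, $\tau$ and the extension range over convex sets, so the isotopy class is well defined. The torus $L_\s$ is the translate by $\tau$ of $\{|x_j|=1\text{ for all }j\}$.

If $\tau'$ is deep for the torus inside $U_{\s,I}$ and $\tau$ is sufficiently deep for $U_{\s,I}$ inside $U$, then $\tau\tau'$ is deep for the torus inside $U$. This gives the first compatibility. For the second, $U_{\s,\{k\}}=U_{\mu_k\s,\{k\}}$ with the same group acting. Mutation multiplies each $y_j$, $j\ne k$, by a function of $y_k$, so the two notions of depth agree.
\end{proof}

\subsection{Points and Matrix Factorizations}

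\begin{lem}\label{pointlike}
Let $Y$ be a smooth affine variety and $\mathcal E\in\Coh(Y)$ a complex with $\mathrm{Ext}^{<0}(\mathcal E,\mathcal E)=0$ and $\mathrm{Ext}^0(\mathcal E,\mathcal E)=\C$. Then $\mathcal E$ is a shift of a point sheaf.
\end{lem}

\begin{proof}
The ring $\cO(Y)$ acts through a character $y$, so the cohomology sheaves are sums of copies of $\cO_y$. A nonzero map from the top one to the bottom one would give a negative self-extension unless they lie in the same degree. So $\mathcal E$ is a shift of $\cO_y^{\oplus r}$, and $r=1$.
\end{proof}

We use the following known results, with the sign conventions of \cite{Sm}.

\begin{thm}\label{algebra}
\begin{enumerate}
\item \cite[Theorem 3]{Sm} Let $\Lambda$ be the exterior algebra on a vector space $V$ in degree one. Take a minimal, strictly unital, graded $A_\infty$-structure on $\Lambda[q]$ which reduces to $\Lambda$ modulo $q$. Define $P\in\C[[V]]$ by $\sum_km_k(\beta,\dots,\beta)=qP(\beta)$. At $q=1$, this algebra is quasi-isomorphic to the endomorphism algebra of the stabilized residue field in $\MF(\C[[V]],P)$.
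\item \cite{Dy,Or} Let $W$ have isolated critical points on a smooth affine variety $Y$. Then $\MF(Y,W-w)$ is the sum, over critical points $y\in W^{-1}(w)$, of the categories $\MF(\hat\cO_y,W-w)$. Each is split-generated by the stabilized residue field and has Hochschild cohomology $\Jac(W)_y$.
\end{enumerate}
\end{thm}

\section{Nodal Tori and A-Side Preliminaries}

\subsection{Nodal Tori}

The circle acts on $M$ with weights $(1,-1,0)$ on $(x,\check x,y)$. For any invariant Stein potential, with Liouville form $\lambda$, the moment map is the value of $\lambda$ on the generator. Its zero level meets each fiber of $y$ in the orbit where the potential is least. So the reduced space is $\C^*_y$, and the fixed point lies over $-1$.

A simple closed curve around $0$ in the reduced space lifts to a Lagrangian, and we may slide the curve until the period of $\lambda$ vanishes. There are three cases. If the curve separates $0$ from $-1$ we get an exact torus $T_-$. If it encloses both we get an exact torus $T_+$. If it passes through $-1$ we get an immersed sphere $S$ with one transverse double point. Both Floer generators at this double point have degree $1$: over the unit circle the sphere is special Lagrangian, and transverse special Lagrangian planes of equal phase in $\C^2$ have index $1$.

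\begin{defn}\label{nodal}
A \emph{nodal torus} in a graded exact symplectic manifold is the image $L$ of
$$S^a\times T^{n-2a}\subset M^a\times(\C^*)^{n-2a}$$
under a graded exact symplectic embedding of a neighborhood, up to scale. It carries the standard spin structure and a rank one local system on its normalization. We allow $a=0$.
\end{defn}

Nodal tori have the following properties.
\begin{enumerate}
\item[(N1)] The self-intersections are clean, and each nondiagonal component of the fiber product of the normalization with itself has degree at least $1$.
\item[(N2)] The restriction of $\lambda$ has a primitive which is a function on the image $L$.
\end{enumerate}
By (N2), the Liouville flow moves $L$ by a Hamiltonian isotopy. Also, $L$ bounds no nonconstant holomorphic discs in an exact manifold, even with corners. So Floer theory with domain-dependent Hamiltonian perturbations applies to $L$ without change, with boundary conditions lifted to the normalization.

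Thus we may adjoin nodal tori to the wrapped category of a Stein manifold $U$. This does not change its split closure, by the generation criterion, and the closed--open map $SH^*(U)\to HH^*(\cW(U))$ is a ring isomorphism \cite{Ab,Ga,GPS}. Floer cohomology of nodal tori is unchanged on passing to a Liouville subdomain containing them, and the closed--open map to such an object factors through Viterbo restriction. Both facts follow from the integrated maximum principle \cite[Lemma 7.2]{AS}.

By (N1), $HF^{<0}(L,L)=0$ and $HF^0(L,L)=\C$. So if $\cW(U)\simeq\Coh(Y)$ with $Y$ smooth and affine, Lemma \ref{pointlike} shows that $L$ corresponds to a shifted point sheaf. The point is the character $\CO\colon SH^0(U)=\cO(Y)\to HF^0(L,L)$. Two nodal tori give the same point if and only if their Floer cohomology is nonzero. For an embedded torus, varying the local system therefore gives an injective morphism $\Spec\C[H_1(L)]\to Y$.

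\subsection{Every Point of the Mirror Is a Nodal Torus}

We repeatedly use two facts about complex varieties. A birational quasi-finite morphism to a smooth variety is an open immersion (Zariski). An injective endomorphism of a variety is surjective (Ax--Grothendieck).

\begin{proof}[Proof of Theorem \ref{points}]
Let $\chi_j$ denote the inverse of the holonomy around the $j$-th coordinate circle of $L_\s$. This identifies local systems on $L_\s$ with $T^\vee_\s$. Write $Y=\Spec SH^0(U)$. We get injective morphisms $f_\s\colon T_\s^\vee\to Y$.

\emph{The case $U=M$.} The constructions in Proposition \ref{embed} can be made circle-invariant. The two seed tori are then invariant and exact, so they lie in the zero level of the moment map. They lie over a small and a large circle in $\C^*_y$, so they are $T_-$ and $T_+$. These are the Chekanov and Clifford tori in the complement of a conic.

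On $T_-$, let $a$ be the orbit along which $x$ winds once, and let $b$ be the loop along which $y$ winds once and $x$ does not wind. Define $a',b'$ on $T_+$ in the same way, with $\check x$ in place of $x$. The wall-crossing formula \cite{Se2,PT} says that the Floer cohomology of the two tori is nonzero when
\begin{equation}\label{wall}
\chi_{a'}=\chi_a^{-1},\qquad\chi_{b'}=\chi_b(1+\chi_a).
\end{equation}
So the two maps $f_\s$ glue over the union of the two cluster tori of $M^\vee$. This union is the complement of one point, and $Y$ is affine, so we obtain a birational quasi-finite morphism $M^\vee\to Y$. Since $Y\cong M^\vee$ by Theorem \ref{HS}, it is an isomorphism.

Tensoring with a nontrivial local system pulled back from $\C_y^*$ fixes $S$, whose normalization is simply connected. It moves every object supported on $T_\pm$ to a different point. Hence $S$ represents the one remaining point.

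\emph{Isolated charts.} Apply the K\"unneth formula \cite{Oa} to \eqref{chart}. We find $\Spec SH^0(U_{\s,I})=U^\vee_{\s,I}$, and every point is represented by a product of copies of $T_\pm$, $S$ and circles.

Now take $I=\{k\}$ and $i\ne k$. The $i$-th coordinate circle of $L_\s$ has $M$-component $\tilde B_{ik}b$. The mutated variable is $x_k'=x^{[-c_k]_+}\check x_k$, so the $i$-th coordinate circle of $L_{\mu_k\s}$ has $M$-component $\tilde B_{ik}b'-[-\tilde B_{ik}]_+a'$. Their components in the torus factor agree. Therefore \eqref{wall} is exactly \eqref{mutation}.

\emph{The general case.} Proposition \ref{embed} and Viterbo restriction give morphisms $f_{\s,I}\colon U^\vee_{\s,I}\to Y$ extending $f_\s$. Each point in the image is represented by a nodal torus. Each $f_{\s,I}$ is injective, since distinct points give objects with vanishing Floer cohomology in the subdomain, and hence in $U$. By the case $I=\{k\}$, all the $f_\s$ define the same rational map from $U^\vee$. The charts cover $U^\vee$, so the $f_{\s,I}$ glue to a birational quasi-finite morphism $U^\vee\to Y$. Since $Y\cong U^\vee$, it is an isomorphism, and we use it to identify the two.
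\end{proof}

\subsection{Nodal Tori in the Compactification}\label{monotone}

From now until Section 6, $X$ is a Fano manifold of dimension $n$, $D$ is a log canonical anticanonical divisor, and $U=X\setminus D$. Let $s_D$ be a section defining $D$. Put $\Omega=s_D^{-1}$ and $\varphi=-\log|s_D|$, for a metric of positive curvature $\omega$. We normalize $d^c$ so that $\lambda=d^c\varphi$ is a primitive of $\omega$ on $U$. For a compact surface $u$ with boundary in $U$,
\begin{equation}\label{area}
\int u^*\omega=\int_{\partial}u^*\lambda+u\cdot D,
\end{equation}
and $u\cdot D$ is the Chern number of $u$ relative to $\Omega$. So nodal tori in $U$ are monotone in $X$. By (N2), a disc with corners on a nodal torus has integer area $u\cdot D$.

Let $K\subset U$ be a Liouville domain containing the nodal tori under discussion. For polygons with boundary only on these, we take Hamiltonian terms supported inside $K$ and almost complex structures of contact type near $\partial K$.

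\begin{lem}\label{compact}
\begin{enumerate}
\item Such a polygon has $u\cdot D\ge0$, with equality only if it stays in $K$. Holomorphic discs of Maslov index $2$ on a nodal torus are somewhere injective.
\item Consider Floer surfaces with boundary on embedded monotone Lagrangians and nodal tori. For generic data, their moduli spaces of dimension at most one have the same compactifications as in the embedded case.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\Sigma$ be a component of the part of the domain mapped outside $K$, after moving $\partial K$ slightly to be transverse. The contact type condition gives $\int_{\partial\Sigma}u^*\lambda\le0$ \cite[Lemma 7.2]{AS}. By \eqref{area}, $u|_\Sigma\cdot D\ge1$. If $u\cdot D=1$ there is exactly one such component, and it is not a multiple cover.

(2) Gromov compactness for clean immersions \cite{IS,Fu} allows one new phenomenon. A bubble tree may be attached at a boundary point where the main component switches branches. The tree has area $k\ge1$, and the corner has degree $e\ge1$ by (N1). Delete the tree and let the corner move freely, as an input. This changes the virtual dimension by $-2k+1-e\le-2$. An ordinary bubble tree also lowers it by at least $2$.

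Stable components and nonconstant strips are regular for generic data, with any number of such corners. So a moduli space of dimension at most one can have a bubble in its limit only if the main component is a constant strip. The endpoints of a generic chord avoid the self-intersections. The bubble is then an ordinary disc of Maslov index $2$, as in the embedded case.
\end{proof}

These are the only properties of the boundary conditions needed in \cite[\S2]{Sh}, beyond duality of Floer complexes, which is unchanged. So the constructions there apply to our larger set of objects. We obtain the disc count $w(L)$, the categories $\Fuk(X)_w$, the unital ring map $\CO$ from quantum to Hochschild cohomology, and the generation criterion \cite[Corollary 2.19]{Sh}:
\begin{quote}
Let $QH^*(X)_w$ be the generalized $w$-eigenspace of $c_1$. If $\mathcal G\subset\Fuk(X)_w$ is a full subcategory and $\CO\colon QH^*(X)_w\to HH^*(\mathcal G)$ is injective, then $\mathcal G$ split-generates.
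\end{quote}
Weight each polygon by $q^{u\cdot D}$. By Lemma \ref{compact}(1), the Floer algebra of a nodal torus is then a $\Z$-graded $A_\infty$-algebra over $\C[q]$. It gives the algebra in $U$ at $q=0$ and the algebra in $X$ at $q=1$.

\section{Quantum Cohomology from a Log Canonical Divisor}

The plan is to find a domain $K\subset U$ so large that it sees all of quantum cohomology, and then to shrink it to its skeleton. Log canonicity gives the bound on degrees which makes the shrinking possible.

\subsection{A Large Domain with Nonnegative Degrees}

For a Liouville domain $K$, write $SH_{<p}^*(K)$ for the Floer cohomology of a Hamiltonian of slope $p$. A set $N\subset X$ is \emph{stably displaceable} if $N\times S^1$ is displaceable in $X\times T^*S^1$.

\begin{prop}\label{domain}
For a suitable choice of $\varphi$, there is a Liouville domain $K\subset U$, whose Liouville form differs from $\lambda$ by an exact form, such that:
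\begin{enumerate}
\item the inclusion induces a graded isomorphism between the completions of $K$ and $U$;
\item $X\setminus\operatorname{int}K$ has a stably displaceable neighborhood;
\item $\partial K$ has finitely many Reeb periods below any bound, and each $SH^*_{<p}(K)$ lies in nonnegative degrees.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: resolving $D$.} A subvariety of positive codimension in a compact K\"ahler manifold is stably displaceable \cite[\S6]{McL}. Fix open neighborhoods $N'\Subset N$ of $D$ with $\overline N$ stably displaceable. Let $\tilde X\to X$ be a projective log resolution which is an isomorphism over $U$, and let $E=\bigcup E_i$ be the preimage of $D$.

Choose an effective divisor $F$ with support $E$ such that $-F$ is relatively ample. Give $\cO(-F)$ a metric whose curvature is positive after adding a large multiple of $\omega$, and with $|s_F|=1$ outside $N'$. For small $\epsilon_0>0$ put $\varphi_0=\varphi+\epsilon_0\log|s_F|$. Then $dd^c\varphi_0$ extends to a K\"ahler form $\omega_0$ on $\tilde X$. Up to a smooth function, $\varphi_0=-\sum w_i\log|z_i|$, where $z_i$ defines $E_i$ and $w_i>0$.

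\emph{Step 2: regularizing.} Let $z_i$ be a smooth section of a Hermitian line bundle with unitary connection, vanishing transversely and positively along $E_i$. It defines \emph{polar coordinates}
$$\rho_i=\pi|z_i|^2,\qquad a_i=\tfrac1{2\pi}\operatorname{Im}(\nabla z_i/z_i).$$
The forms $\sigma_i=d\rho_i\wedge a_i$, $\rho_ia_i$ and $da_i$ are smooth across $E_i$.

By \cite{MTZ}, in the form stated in \cite[\S2]{GP}, there is a path of cohomologous symplectic forms $\omega_t$ on $\tilde X$ with the following properties. It is constant outside an arbitrarily small neighborhood of the singular locus of $E$. Every intersection $E_S=\bigcap_{i\in S}E_i$ is symplectic with its complex orientation. Finally, $\omega_1$ has a regularization. The last condition provides polar coordinates for which $\rho_i$ generates a circle action $R_i$ near $E_i$, of weight one on the normal bundle. Near $E_i\cap E_j$ the actions commute and $R_i$ preserves $\rho_j$ and $a_j$.

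The singular locus has real codimension $4$, so $\omega_t=\omega_0+d\alpha_t$ with $\alpha_t$ supported over $N'$ and $\alpha_0=0$. Join the holomorphic polar coordinates to the regularized ones by a path $(z_i^t,\nabla^t)$. With cutoffs $\zeta_i$ equal to $1$ near $E_i$, set
$$\lambda_t=d^c\varphi_0+\alpha_t-\tfrac1{2\pi}\sum_iw_i\,d\bigl(\zeta_i\arg(z_i^t/z_i^0)\bigr)+t\,df.$$
Then $d\lambda_t=\omega_t$, and $\lambda_t+\sum w_i\zeta_ia_i^t$ is smooth on $\tilde X$.

We choose the smooth function $f$, supported near $E$, so that $\lambda_1$ is $R_i$-invariant near each $E_i$. To do so, take $\zeta_i$ to be a function of $\rho_i^1$, and average the smooth part of $\lambda_1$ over each $R_i$ in turn. Near $E_i$, averaging adds the differential of a function vanishing on $E_i$. We cut that function off by a function of $\rho_i^1$, which preserves the invariances already obtained.

\emph{Step 3: comparing the two ends of the path.} We need to move domains from $t=1$ to $t=0$ with almost no loss of size. Choose $A$ large and $\eta$ small. Let $h$ be a function supported in $[0,\eta]$ with $h(\rho)=A\rho$ near $0$, $0\le h\le\eta$ and $h'\ge-\eta$. Put $\lambda_t'=\lambda_t+\sum h(\rho_i^t)a_i^t$. Its differential is
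$$\omega_t'=\omega''+\sum m_i\sigma_i,\qquad m_i=\max(h'(\rho_i),0),\qquad\omega''=\omega_t+O(\eta).$$
Write $\sigma_S$ and $m_S$ for products over $i\in S$. Where $\rho_i\le\eta$ for all $i\in S$, the form $\sigma_S\wedge(\omega'')^{n-|S|}$ is uniformly positive. As $\sigma_i^2=0$, expanding $(\omega_t')^n$ shows that $\omega_t'$ is symplectic.

Let $Z_t$ be the Liouville field of $\lambda_t'$, and let $\psi_t=-\sum w_i\zeta_i\log|z_i^t|$. We claim that for large $A$ there is $c>0$ with
\begin{equation}\label{outward}
d\psi_t(Z_t)\ge c\,|d\psi_t|^2\quad\text{near }E.
\end{equation}
Work near a point lying on exactly the $E_i$ with $i\in I$, so that $m_i=A$ for $i\in I$. We have
$$d\psi_t(Z_t)\,(\omega_t')^n=n\,d\psi_t\wedge\lambda_t'\wedge(\omega_t')^{n-1}.$$
Up to an error $O(\sum_{i\in I}|z_i|^{-1})$, the form $d\psi_t\wedge\lambda_t'$ is $\sum_{i,j\in I}w_iw_j\,d\log|z_i|\wedge a_j$. Expand $(\omega_t')^{n-1}$ in the $\sigma_S$, and group the terms by $S'=S\setminus I$. The $(i,j)$ term vanishes unless $i,j\notin S$. The terms with $i=j$ and $S\cap I=I\setminus i$ contribute at least
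$$c_1A^{|I|-1}m_{S'}\sum_{i\in I}|z_i|^{-2}.$$
All the others are bounded by $c_2A^{|I|-2}m_{S'}\sum_{i\in I}|z_i|^{-2}$. The constants $c_1,c_2>0$ do not depend on $A$, $\eta$ or $t$. This proves \eqref{outward}.

Up to an exact form, $\dot\lambda_t'$ is a smooth form $\beta_t$ on $\tilde X$, supported over $N'$. Define the bounded vector field $V_t$ by $\iota_{V_t}\omega_t'=-\beta_t$. For $\epsilon>0$, let $\Phi_t$ be the flow of $V_t+\epsilon Z_t$, with $\Phi_1=\mathrm{id}$. Since $\dot\psi_t$ is bounded, \eqref{outward} shows that $\psi_t$ increases along flow lines near $E$. So $\Phi_t$ is defined on all of $U$ for $0\le t\le1$, and
$$\Phi_0^*\lambda_0'=e^{-\epsilon}\lambda_1'+\text{exact}.$$
For small $\epsilon$, the flow moves $X\setminus N$ only slightly. Hence $X\setminus N\subset\Phi_0(X\setminus N')$.

\emph{Step 4: the domain.} The form $\lambda_1'$ is $R_i$-invariant near $E_i$. Its value on the generator of $R_i$ is $\mu_i-w_i$, where $\mu_i\ge0$ is a moment map vanishing on $E_i$. Thus $Z_1\mu_i=\mu_i-w_i$. Let $g\ge0$ be convex and nonincreasing, with $g(0)=2$ and very small support. Then $K'=\{\sum g(\mu_i)\le1\}$ is a Liouville domain, and its interior contains $X\setminus N'$. Put $K=\Phi_0(K')$.

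At $t=0$ we have $\lambda_0'=d^c\varphi_0'$, where $\varphi_0'-\varphi_0$ is smooth and supported over $N'$. The form $\omega_0'$ is nondegenerate and of type $(1,1)$, so it is K\"ahler. Since $\varphi_0'-\varphi\to-\infty$ along $D$, a regularized maximum of $\varphi_0'$ and $\varphi-C$, for large $C$, equals $\varphi_0'$ near $K$ and $\varphi-C$ near $D$. Take this as the new $\varphi$. The K\"ahler form on $X$ changes by a Moser isotopy supported in $N'$, so $N$ remains stably displaceable. This gives (2). By \eqref{outward}, large sublevel sets of $\psi_t$ form a Liouville homotopy. Together with the embeddings $\Phi_t$, this gives (1).

For (3) we work on $K'$. Near a Reeb orbit, the radial coordinate is a function of the $\mu_i$, decreasing in each. So a radial Hamiltonian has flow $x\mapsto\exp(t\,v(\mu(x)))\cdot x$. A closed orbit has $v=-(v_i)$ with $v_i\in\Z_{\ge0}$. Its period is $\sum v_i(w_i-\mu_i)$, evaluated where $\sum v_i\mu_i$ is least on the convex set $\{\sum g(\mu_i)\le1\}$. There is one period for each $v$, and it grows linearly with $v$. So the periods are discrete.

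The linearized flow is that of a loop in the torus, composed with a unipotent shear. Relative to $\Omega$, the loop $R_i$ has Maslov index $1+\ord_{E_i}\Omega$. This is nonnegative, because $(X,D)$ is log canonical. So the orbit has mean index $-2\sum v_i(1+\ord_{E_i}\Omega)\le0$. The Conley--Zehnder index differs from the mean index by at most $n$, and the mean index is continuous. After a small nondegenerate perturbation, every orbit therefore has degree $n-\mu_{CZ}\ge0$.
\end{proof}

We fix $K$ and change $\lambda$ by an exact form to agree with its Liouville form. Let $r$ be the radial coordinate, $K_t=\{r\le t\}$, and $K_0$ the skeleton.

\subsection{Action Windows}

The Floer complex $CF^*(H)$ of a Hamiltonian on $X$ is free over $\C[q^{\pm1}]$. An orbit $\gamma\subset U$ is graded by $\Omega$, a cylinder $u$ has weight $q^{u\cdot D}$, and the action is
$$\cA(q^k\gamma)=k+\int H\,dt-\int\gamma^*\lambda.$$
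Orbits meeting $D$ are treated using a capping disc. Differentials and monotone continuation maps raise action by at least the energy. For compact $\Sigma\subset X$ put
$$SH^*_X(\Sigma)_{(a,b]}=\varinjlim_{H|_\Sigma<0}HF^*_{(a,b]}(H).$$
We define $SH^*_{\hat K}(\Sigma)_{(a,b]}$ in the same way on the completion $\hat K$, over $\C$, using Hamiltonians constant at infinity. For $\Sigma=K_t$ with $t>0$, this is ordinary filtered symplectic cohomology \cite[\S5]{CO}. The constant orbits have action $0$, and a Reeb orbit of period $p$ has action $-tp$. The groups for $K_0$ are the limits of these as $t\to0$.

Fix $\epsilon>0$ with $K_{1+2\epsilon}\subset U$, and fix the almost complex structure on the \emph{shell} $\{1+\epsilon\le r\le1+2\epsilon\}$. By the monotonicity lemma there is $\hbar\in(0,\frac12)$ such that a holomorphic curve crossing the shell has area greater than $\hbar$.

\begin{lem}\label{local}
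For $b-a<\hbar$ and $t\in[0,1]$ there is an isomorphism, natural in $t$ and in the window,
$$SH^*_X(K_t)_{(a,b]}\cong\bigoplus_{k\in\Z}q^k\,SH^*_{\hat K}(K_t)_{(a-k,b-k]}.$$
\end{lem}

\begin{proof}
Use Hamiltonians equal to a constant $C$ outside $K_{1+\epsilon}$, with $C+\Z$ disjoint from $[a,b]$. These are cofinal on both sides. All generators in the window lie in $K_{1+\epsilon}$. A Floer or continuation trajectory between them has energy less than $\hbar$ and is holomorphic in the shell. So it stays in $K_{1+2\epsilon}$, and both sides are computed by the same complexes. The constant orbits outside are degenerate, but their actions avoid the window. By Gromov compactness, a small perturbation of them does not affect the argument.
\end{proof}

Fix a degree $m$ and an integer $k_0>(m+3)/2$. By Proposition \ref{domain}(3), the groups $SH^*_{\hat K}(K_t)_{(a,b]}$ vanish in degrees below $-1$. So in degrees at most $m+2$, only $k<k_0$ contributes in Lemma \ref{local}. By a \emph{line} we mean a function $t\mapsto k-tp$, where $k<k_0$ is an integer and $p$ is zero or a period. On a compact interval in $(0,1]$, only finitely many lines rise above a given level. Subdividing windows and using exact sequences gives three consequences.
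\begin{enumerate}
\item[(W1)] If $k_0\le a<b<\infty$, then $SH^*_X(K_t)_{(a,b]}$ vanishes in degrees at most $m+2$.
\item[(W2)] If no line takes the value $a$ or $b$ on $[t,t']\subset(0,1]$, then restriction from $K_{t'}$ to $K_t$ is an isomorphism in degree $m$ and window $(a,b]$.
\item[(W3)] $SH^*_X(K_0)_{(a,b]}$ is zero if $(a,b]$ contains no integer. It is $q^kSH^*(U)$ if $k$ is the only integer in $(a,b]$.
\end{enumerate}
For (W2), use compactness to reduce to short intervals $[t,t']$, and subdivide the window at levels missed by all lines.

\subsection{The Spectral Sequence}

\begin{lem}\label{full}
The map $(QH^*(X)[q^{\pm1}])^m\to SH^m_X(K)_{(-\infty,k_0]}$ is an isomorphism.
\end{lem}

\begin{proof}
We use Varolgunes' relative symplectic cohomology over the Novikov ring $\Lambda_0$, with fraction field $\Lambda_{\mathrm{Nov}}$. Over $\Lambda_{\mathrm{Nov}}$ it vanishes on stably displaceable compact sets, and it satisfies Mayer--Vietoris for domains with disjoint boundaries \cite{Va1,Va2,TV}. Apply this to $K$ and a slight enlargement of its complement. By Proposition \ref{domain}(2), restriction from $X$ to $K$ is an isomorphism over $\Lambda_{\mathrm{Nov}}$.

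Let $Q$ be the cone of the restriction map over $\Lambda_0$. Then $Q\otimes\Lambda_{\mathrm{Nov}}$ is an acyclic complex of Banach spaces. By the open mapping theorem, some power $T^e$ of the Novikov variable kills $H(Q)$. Since $Q$ is torsion free, $T^{2e}$ kills $H(Q/T^c)$ for every $c>0$.

The complex $Q/T^c$ is graded by the class of $\cA(\gamma)-l$ in $\R/\Z$ on a generator $T^l\gamma$. Its graded pieces are the cones $Q_{(a,a+c]}$ of restriction in windows of length $c$. Which endpoint is included does not matter in the limit over $H$. Multiplication by $T^{2e}$ is the natural map which lowers the window by $2e$. Letting $a\to-\infty$, we find that
$$H^*(Q_{(-\infty,k_0+2e]})\to H^*(Q_{(-\infty,k_0]})$$
is zero. On the other hand, $SH^*_X(X)_{(a,b]}=\bigoplus_{a<k\le b}q^kH^*(X)$. Together with (W1), this shows that the displayed map is an isomorphism in degrees at most $m$. So its target vanishes in those degrees, and the lemma follows.
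\end{proof}

\begin{lem}\label{shrink}
For $t\in[0,1]$, restriction $SH^m_X(K)_{(-\infty,k_0]}\to SH^m_X(K_t)_{(-\infty,k_0]}$ is an isomorphism.
\end{lem}

\begin{proof}
The case $t=0$ follows by taking a limit, so let $t>0$. Put $G(\tau,a)=SH_X^m(K_\tau)_{(a,k_0]}$. For $B>0$ consider the level $a(\tau)=k_0-\tau B$. If a line $k-\tau p$ meets it at time $\tau$, then $p=B-(k_0-k)/\tau<B$. So the level descends faster than every line it meets.

Fix $\tau$. For $\tau_-<\tau$ close to $\tau$, it follows that no line takes the value $a(\tau_-)$ on $[\tau_-,\tau]$. Likewise, for $\tau_+>\tau$ close to $\tau$, no line takes the value $a(\tau_+)$ on $[\tau,\tau_+]$. By compactness, we can divide $[t,1]$ into finitely many intervals $[\tau,\tau']$, each with a level $a\in[a(\tau'),a(\tau)]$ missed by all lines. By (W2) we obtain maps
$$G(\tau,a(\tau))\to G(\tau,a)\cong G(\tau',a)\to G(\tau',a(\tau')).$$
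Their composite is a map $G(t,a(t))\to G(1,a(1))$. Composing it with restriction, in either order, gives the natural map which lowers the level from $a(t)$ to $a(1)$. As $B\to\infty$ both levels tend to $-\infty$. Hence restriction is bijective in the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ss}]
Let $\mathcal C$ be the uncompleted mapping telescope of the complexes $CF^*(H)$, for a cofinal sequence of Hamiltonians negative on $K_0$. Its cohomology is $QH^*(X)[q^{\pm1}]$. Let $F^k\subset\mathcal C$ be the part of action greater than $k-\frac12$. This filtration is exhaustive, and $H^*(F^k/F^{k+1})=q^kSH^*(U)$ by (W3). By Lemmas \ref{full} and \ref{shrink}, in any given degree $H^*(\mathcal C)\to H^*(\mathcal C/F^k)$ is an isomorphism for large $k$. So $H^m(F^k)=0$ for $k$ large, and the spectral sequence converges.
\end{proof}

Since $SH^{<0}(U)=0$, descending induction gives $H^m(F^k)=0$ whenever $2k>m$. Therefore $H^0(F^0)=SH^0(U)$, and we obtain a linear map
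$$\kappa\colon SH^0(U)\to(QH^*(X)[q^{\pm1}])^0=QH^{\mathrm{even}}(X).$$
Write the first differential as $qd_1$. Then $\kappa$ kills $d_1SH^1(U)$.

\section{HMS for Fano Compactifications}

We now assume the hypotheses of Theorem \ref{criterion}. The Hochschild--Kostant--Rosenberg theorem gives $SH^*(U)=\Gamma(Y,\bigwedge^*T_Y)$. We compute $d_1$ by testing it against the formal neighborhood of each point of $Y$.

\subsection{The Local Potentials}

Fix $y\in Y$ and $L=L_y$. By the Liouville flow we may move $L$ into $K_t$, for $t>0$ as small as we like. This changes its Floer algebra by a $\C[q]$-linear quasi-isomorphism.

Modulo $q$, the Floer algebra is $\mathrm{RHom}(\cO_y,\cO_y)$, which is quasi-isomorphic to the exterior algebra $\Lambda=\bigwedge^*T_yY$. By homological perturbation, we may replace the Floer algebra by a strictly unital graded $A_\infty$-structure on $\Lambda[q]$ which reduces to $\Lambda$. For degree reasons,
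$$\sum_{k\ge1}m_k(\beta,\dots,\beta)=qP_y(\beta)\cdot1\qquad(\beta\in\Lambda^1)$$
for a power series $P_y\in\C[[\Lambda^1]]$ with no constant term.

Modulo $q$, the tautological element $\beta$ defines the universal deformation of $\cO_y$. It therefore identifies $\C[[\Lambda^1]]$ with $\hat\cO_{Y,y}$. Let $R$ be an Artinian quotient of this ring, and let $A_R$ be $\Lambda\otimes R[q^{\pm1}]$ with the operations $m_k^\beta$ deformed by $\beta$. The differential $m_1^\beta$ vanishes modulo $q$ and is a derivation of $m_2^\beta$. It satisfies
\begin{equation}\label{diff}
m_1^\beta(v)=q\,\partial_vP_y\qquad(v\in\Lambda^1).
\end{equation}
So its coefficient of $q$ is contraction with $dP_y$.

The closed--open map of $U$ for the object $(L,\beta)$ is a ring map $\ev\colon SH^*(U)\to\Lambda\otimes R$. It is restriction of polyvector fields to $\Spec R$. This holds in degree zero by construction. It holds in degree one because a vector field acts on a family of sheaves by its Kodaira--Spencer class. It then holds in all degrees by multiplicativity.

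Put $\delta=\hbar/4$. Let $(A_R)_{(a,b]}$ be the subquotient of $A_R$ spanned by the powers $q^j$ with $a<j\le b$.

\begin{lem}\label{CO}
Suppose $L\subset\operatorname{int}K_t$. For $a,b\in(\Z\pm\delta)\cup\{\pm\infty\}$ there are maps
$$\CO_R\colon SH^*_X(K_t)_{(a,b]}\to H^*((A_R)_{(a,b]}),$$
compatible with long exact sequences. For the window $(-\infty,\infty)$, this is the closed--open map of $X$ evaluated on $(L,\beta)$. For the window $(k-\delta,k+\delta]$, it is restriction to $K_0$ followed by $q^k\ev$.
\end{lem}

\begin{proof}
Count discs with an interior input puncture, one boundary output, and boundary inputs at which $\beta$ is inserted. Since $R$ is Artinian, the number of inputs is bounded. Take $H$ very small on $K_t$. Use the Hamiltonian term $H\theta$, where $\theta$ is a closed one-form equal to $dt$ near the interior puncture and zero on the strip-like ends. Cut it off near $L$ along the boundary of the disc, and take the perturbation data of $L$ very small.

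By (N2), the chords of $L$ have very small action. So by \eqref{area}, a solution with input $q^k\gamma$ and output of weight $q^j$ has energy $E$ satisfying
\begin{equation}\label{energy}
0\le E\le j-\cA(q^k\gamma)+\delta/2.
\end{equation}
The same bound holds for the homotopies comparing these maps under monotone continuation. Compactness is given by Lemma \ref{compact}. The first inequality shows that the maps preserve the stated windows. Without windows, composing with the PSS isomorphism gives the usual closed--open map.

In the window $(k-\delta,k+\delta]$, the bound gives $E<\hbar$. With the Hamiltonians of Lemma \ref{local}, the solutions therefore stay in $K_{1+2\epsilon}$. So the map kills all summands in that lemma except the $k$-th, where it is the closed--open map of $\hat K$. Restriction to $K_0$ also kills the other summands, and on the $k$-th it is the natural map to $q^kSH^*(U)$.
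\end{proof}

\begin{prop}\label{potential}
There is $W\in\cO(Y)$ such that:
\begin{enumerate}
\item $d_1$ is contraction with $dW$;
\item $w(L_y)=W(y)$ and $P_y=W-W(y)$ for every $y$;
\item $\kappa(W)=q^{-1}c_1(X)$, and $\CO_R(\kappa(f))=f|_R\cdot1$ for all $f\in\cO(Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Every class for $K_0$ comes from some $K_t$, and we always move $L$ into that $K_t$. By (W3), $qd_1$ is the connecting map from the window $(-\delta,1-\delta]$ to the window $(1-\delta,1+\delta]$. So Lemma \ref{CO} and \eqref{diff} give
$$\ev(d_1\xi)=\iota_{dP_y}\ev(\xi)$$
for all $\xi$, $y$ and $R$. Hence $d_1$ is $\cO(Y)$-linear. It is contraction with a regular one-form $\alpha$, whose expansion at each $y$ is $dP_y$. Applying Lemma \ref{CO} to the window $(-\delta,\infty)$ in degree zero gives the second claim in (3).

We now construct $W$. Let $D_i$ be a component of $D$. Represent it by a smooth cycle $Z_i$ in the complement of $K_{1+2\epsilon}$. Take $H$ as in Lemma \ref{local}, with $H>-\delta$ and $C\in\frac12+\Z$ large. The PSS cocycle of $Z_i$ counts planes passing through $Z_i$. Such a plane either ends on an outer constant orbit, which has large action, or crosses the shell. In both cases its output has action greater than $\delta$. The same holds for the homotopies comparing different $H$. So $[D_i]$ lifts to a class in
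$$SH^2_X(K_0)_{(\delta,\infty)}=H^2(F^1)=q\,SH^0(U).$$
Call this class $qW_i$, and put $W=\sum W_i$. Then $q\kappa(W)=[D]=c_1(X)$.

Take $R=\C$. The image of the PSS cocycle under $\CO_R$ is homotopic to the count of discs on $L$ with an interior point on $Z_i$. That count is homotopic to $q\,w_i(L)\cdot1$, where $w_i(L)$ counts Maslov index $2$ discs with multiplicity $u\cdot D_i$; see \cite[Lemma 6.7]{Au} and \cite[\S2]{Sh}. All discs in these homotopies cross the shell, so they carry positive powers of $q$. The equality therefore holds in $H^2((A_R)_{(\delta,\infty)})=q\C$. By Lemma \ref{CO},
\begin{equation}\label{BS}
W_i(y)=w_i(L_y),\qquad W(y)=w(L_y).
\end{equation}

It remains to see that $\alpha=dW$. Let $L$ be one of the embedded tori. Its local systems $\rho$ sweep out a dense open subset of $Y$, on which $W$ is the disc potential by \eqref{BS}. The first order deformation of $(L,\rho)$ with class $v\in H^1(L)$ is the corresponding first order deformation of $\rho$. So the linear term of $P_y$ is the derivative of the disc potential at $\rho$. Thus $\alpha=dW$ on a dense open set, and hence everywhere. Now $dP_y=dW$ for every $y$, which gives (1) and (2).
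\end{proof}

\subsection{The Main HMS Theorem}

\begin{proof}[Proof of Theorem \ref{criterion}]
By Proposition \ref{potential}(1), $\kappa$ factors through $\Jac(W)$. Let $y$ be a critical point and let $R$ be an Artinian quotient of $\Jac(W)_y$. By \eqref{diff}, $m_1^\beta$ vanishes on $\Lambda^1$. Since $\Lambda^1$ generates $A_R$, it vanishes identically. So $R\cdot1$ injects into $H^*(A_R)$. If $\kappa(f)=0$, Proposition \ref{potential}(3) now shows that $f$ vanishes in every such $R$. By Krull's intersection theorem, $f=0$ in $\Jac(W)$.

Thus $\Jac(W)$ injects into $QH^*(X)$, and so it is finite dimensional. The critical points are therefore isolated, and the Koszul complex $(\Gamma(Y,\bigwedge^*T_Y),\iota_{dW})$ has cohomology $\Jac(W)$, in degree zero. The spectral sequence of Theorem \ref{ss} degenerates at $E_2$. Hence $\kappa\colon\Jac(W)\to QH^*(X)$ is bijective.

Take $R=\Jac(W)_y$ for each critical point $y$, and set $q=1$. The product of the maps $\CO_R$ is a ring homomorphism, and its composite with $\kappa$ is the injective ring map $f\mapsto(f|_R\cdot1)_y$. So $\kappa$ is a ring isomorphism. It takes $W$ to $c_1(X)$, and so it identifies $QH^*(X)_w$ with the sum of the $\Jac(W)_y$ over $W(y)=w$.

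Let $\mathcal G_w$ consist of the $L_y$ with $y$ critical and $W(y)=w$. These are objects of $\Fuk(X)_w$ by Proposition \ref{potential}(2). Each $\CO_R$ factors through the Hochschild cohomology of $L_y$, so $QH^*(X)_w\to HH^*(\mathcal G_w)$ is injective. By the generation criterion, $\mathcal G_w$ split-generates $\Fuk(X)_w$.

Distinct $L_y$ are orthogonal, because the idempotent of $\Jac(W)_y$ acts as the identity on $L_y$ and as zero on the others. The Floer algebra of $L_y$ is minimal, with potential $P_y=W-w$. Theorem \ref{algebra} now gives
$$\Fuk(X)_w\simeq\bigoplus_{y}\MF(\hat\cO_y,W-w)\simeq\MF(Y,W-w).$$
Finally, the closed--open map is injective, and its target has dimension $\dim\Jac(W)$ by Theorem \ref{algebra}(2). So it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The form $\Omega$ is the invariant form of a torus, so it has at most a simple pole along every divisor over $X$. Hence $D=X\setminus U=-\operatorname{div}\Omega$ is anticanonical and $(X,D)$ is log canonical. Theorems \ref{HS} and \ref{points} supply the hypotheses of Theorem \ref{criterion}. The restriction of $W$ to $T_\s^\vee$ is the disc potential of $L_\s$ by \eqref{BS}.
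\end{proof}

If every critical point lies in a cluster torus, all the generators are embedded. In that case the theorem holds for the usual monotone Fukaya category. In general, the usual category is a full subcategory of ours.

\section{Applications and Examples}

\subsection{The Superpotential}

Let $X$ be as in Theorem \ref{main}. We have $W=\sum W_i$, with one summand for each component $D_i$ of the boundary. Following \cite[\S9]{GHKK}, call a seed \emph{optimized} for $D_i$ if no $y_k$ has a pole along $D_i$.

\begin{prop}\label{explicit}
If $\s$ is optimized for $D_i$, then $W_i=\prod_j\chi_j^{-v_j}$ on $T_\s^\vee$, where $v_j=\ord_{D_i}x_j$.
\end{prop}

\begin{proof}
In the proof of Proposition \ref{embed}, take $\varphi$ to be a potential for $c_1(X)$. The extended function, divided by $A$, is then another such potential, and the literal torus $L_\s=\{|x_j|=\tau_j\}$ is exact for it. Disc counts are invariant under monotone deformation. So we may compute \eqref{BS} for this torus with the integrable complex structure. Rational curves of Chern number $1$ are not free, so they miss a general point of $L_\s$.

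Let $u$ be a disc of Maslov index $2$ meeting $D_i$. It meets $D$ once, transversely and at a smooth point, say at $z=0$. For frozen $j$ put $g_j=x_j^{-1}$. Since $\s$ is optimized, each $x_jg_j$ is holomorphic along $u$. By the maximum principle, $|x_jg_j-1|<1/2$ on the whole disc. So $x_j\circ u$ has no zeros away from $0$, and $\ord_{D_i}g_j=-v_j$.

At $0$, the orders of $x_j\circ u$ and $g_j\circ u$ are at least $v_j$ and $-v_j$, and they sum to zero. So $z^{-v_j}x_j\circ u$ is nowhere zero, and it has constant modulus on the boundary. It is therefore constant, and $u(z)=z^v\cdot p$ for some $p\in L_\s$.

Conversely, $D_i$ is a pole of $\Omega$, so it is the toric divisor of the primitive vector $v$ \cite[Lemma 1.4]{GHK}. For general $p$, the disc $z^v\cdot p$ therefore lies in an open set where $X$ agrees with $\C\times(\C^*)^{n-1}$. It is regular and counts $+1$ \cite{Cho}. Its holonomy is $\prod\chi_j^{-v_j}$.
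\end{proof}

So when every boundary divisor has an optimized seed, $W$ is the potential of Gross, Hacking, Keel and Kontsevich \cite[\S9]{GHKK}. For Grassmannians, that potential is compared with the Marsh--Rietsch potential in \cite{SW}.

\subsection{Positroid and Projected Richardson Varieties}

\begin{proof}[Proof of Corollary \ref{positroid}]
Let $\overline\Pi\subset G/P$ be a projected Richardson variety, with open stratum $\Pi$. Positroid varieties are the case where $G/P$ is a Grassmannian. The stratum $\Pi$ is isomorphic to an open Richardson variety \cite{KLS}, hence to a braid variety \cite{CGGLSS}. So it is an RFR sink-recurrent cluster variety \cite{GLSB}. Its dual is the corresponding variety for the Langlands dual group \cite[Corollary 1.4 and its proof]{HS1}. In type $A$ the dual is $\Pi$ itself.

By \cite{KLS}, $\overline\Pi$ is normal, and its boundary is an anticanonical divisor which is compatibly Frobenius split in positive characteristic. The pair is therefore log canonical \cite{HW}. So there is a volume form $\Omega'$ on $\Pi$ with a pole along each boundary divisor, and with at most simple poles on every birational model. On a cluster torus, $\Omega'/\Omega$ is a Laurent polynomial with no pole along any toric divisor. It is therefore constant.

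A small desingularization $X\to\overline\Pi$ is an isomorphism over the smooth locus, so $X$ contains $\Pi$. The divisors of $X\setminus\Pi$ are the strict transforms of the boundary divisors. If $X$ is Fano, it is thus a Fano compactification of $\Pi$, and Theorem \ref{main} applies.
\end{proof}

\begin{exmp}\label{singular}
Fix a subspace $F\subset\C^N$ of dimension $m$, and integers with $0<j<\min(k,m)$ and $k+m<N$. The Schubert variety
$$\overline\Pi=\{V\in Gr(k,N):\dim(V\cap F)\ge j\}$$
is a closed positroid variety. It is resolved by
$$X=\{(V,H):V+F\subset H,\ \dim H=k+m-j\},$$
a bundle with fiber $Gr(k,k+m-j)$ over $Gr(k-j,N-m)$. The exceptional locus is nonempty of codimension $j+1\ge2$. So the resolution is small and $\overline\Pi$ is singular. If $h_V$ and $h_H$ are the Pl\"ucker classes of $V$ and $H$, then
$$-K_X=(k+m-j)\,h_V+(N-k-m)\,h_H,$$
which is ample. Hence $\Fuk(X)_w\simeq\MF(\Pi,W-w)$ for every $w$.
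\end{exmp}

\begin{exmp}
Let $X=G/P$. Then $U^\vee$ is the open Richardson variety underlying Rietsch's mirror \cite{Ri}. Theorem \ref{main} identifies each summand of the Fukaya category with the matrix factorizations of the corresponding singularity of $W$, whether or not quantum cohomology is semisimple. Here $W$ is the disc potential of the cluster tori; we have not compared it with Rietsch's formula in general type.
\end{exmp}

\end{document}
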